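\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{xpl}{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Mb}{\overline{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Symplectic forms, tangency curves and double Kodaira fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
LeBrun showed that certain complex surfaces with two Kodaira fibrations carry, after reversal of orientation, two inequivalent symplectic structures, one for each fibration. We prove that no complex surface has a third Kodaira fibration, which answers a question of Catanese and Salter. There are nevertheless many more symplectic structures. They come from the curve along which the two fibrations are tangent, and on suitable finite covers of any doubly fibered surface of non-zero signature their number grows exponentially with the Euler characteristic. For Kodaira's original examples and their covers, we determine all the real Chern classes of symplectic forms inducing the reversed orientation.
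\end{abstract}

\maketitle

How many different symplectic structures can a closed oriented $4$--manifold carry? Let us call two orientation-compatible symplectic forms $\omega$ and $\omega'$ \emph{equivalent} if, for some diffeomorphism $\Phi$, a path of symplectic forms joins $\omega$ to $\Phi^*\omega'$ or to $-\Phi^*\omega'$. The first inequivalent forms were found by McMullen and Taubes \cite{mct}. Smith \cite{smith}, Vidussi \cite{vid} and Hamilton \cite{ham} later produced arbitrarily many by cutting and pasting along tori. LeBrun \cite{leb} found a different source: under a numerical hypothesis, the two fibrations of a doubly Kodaira-fibered surface give two inequivalent forms on its orientation-reversed version. To our knowledge, no third form has been exhibited on these manifolds. In this note we replace LeBrun's hypothesis by a necessary and sufficient condition, and show that his two forms belong to a family which can be exponentially large. For Kodaira's examples, this family accounts for every Chern class that a symplectic form can have.

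By a \emph{Kodaira fibration} we mean a holomorphic submersion $f\colon M\to B$ of a compact complex surface onto a curve, with connected fibers, whose base and fiber have genus at least $2$. We identify two such fibrations if they have the same fibers. The surface $M$ is aspherical and projective; fix a K\"ahler form $\psi$ on it. We write $\Mb$ for $M$ with the opposite orientation, but inequalities between $4$--forms always refer to the complex orientation. Thus a symplectic form on $\Mb$ is a closed $2$--form with $\omega^2<0$.

Give $B$ its hyperbolic metric, and let $\varphi$ be the pull-back to $M$ of $1/2\pi$ times the area form. For small $\varepsilon>0$, the form $\varepsilon\psi-\varphi$ is symplectic on $\Mb$ and positive on the fibers \cite{leb}. These two properties determine it up to deformation. Indeed, if $\omega$ and $\omega'$ both have them, then so do $\omega-T\varphi$ and $\omega'-T\varphi$ for every $T\geq0$, and for large $T$ so does the segment joining these forms.

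\begin{xpl}[Kodaira \cite{kod}]
Take an unramified double cover $B_1\to C$ of a curve of genus at least $2$, with deck involution $\iota$, and let $p\colon B_2\to B_1$ be the mod $2$ homology cover. There is a double cover $M$ of $B_1\times B_2$ branched along the disjoint graphs of $p$ and $\iota\circ p$. Its projections to $B_1$ and $B_2$ are Kodaira fibrations, and its signature $\tau(M)$ is positive.
\end{xpl}

\begin{defn}
A \emph{doubly fibered surface} is a compact complex surface $M$ with $\tau(M)\neq0$, together with two different Kodaira fibrations $f_j\colon M\to B_j$, $j=1,2$. Its \emph{tangency curve} $R$ is the zero set of $df_1\wedge df_2$. We write $R_1,\dots,R_n$ for the connected components of $R$.
\end{defn}

Let $\varphi_j$ be the form $\varphi$ belonging to $f_j$, and put $\omega_j=\varepsilon\psi-\varphi_j$. LeBrun's theorem says that $\omega_1$ and $\omega_2$ are inequivalent provided that $g_2-1$ does not divide $r(g_1-1)$, where $g_j$ is the genus of $B_j$ and $r$ is the degree of $(f_1,f_2)$.

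\begin{thm}\label{main}
Let $(M,f_1,f_2)$ be any doubly fibered surface.
\begin{enumerate}
\item[(i)] The forms $\omega_1$ and $\omega_2$ are equivalent if and only if some diffeomorphism of $M$ takes the fibers of $f_1$ to those of $f_2$. In particular, they are inequivalent whenever $g_1\neq g_2$.
\item[(ii)] $\Mb$ carries at least $\lfloor n/2\rfloor+1$ pairwise inequivalent symplectic forms, and at least $n+1$ if there is no diffeomorphism as in {\rm(i)}.
\item[(iii)] $M$ has a finite unramified cover $M'$ with the following property. For every sufficiently large prime $d$, there is a $d$--fold unramified cover $M_d\to M'$ such that $\Mb_d$ carries more than $2^{d-1}/d^2$ pairwise inequivalent symplectic forms.
\end{enumerate}
\end{thm}

In the Example, $n=2$ and $g_1\neq g_2$, so there is already a third symplectic structure. It would be natural to look for a third fibration behind it. Smooth surface bundles can fiber in arbitrarily many ways \cite{sal}, and Catanese \cite{cat} and Salter \cite{sal} asked whether a complex surface can have three Kodaira fibrations. Chen \cite{chen} excluded this for the Atiyah--Kodaira manifold, and Llosa Isenrich and Py \cite{lip} found restrictions on any example. We settle the question, and the answer will give us control of the diffeomorphisms of $M$.

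\begin{thm}\label{two}
A compact complex surface has at most two Kodaira fibrations.
\end{thm}

Both theorems rest on a description of the tangency curve. Catanese and Rollenske \cite{cr} studied double fibrations whose branch curve is assumed to be unramified over both bases. The next lemma shows that upstairs, in $M$, this is automatic. A \emph{uniformizing coordinate} on $B_j$ is a local inverse of a universal covering map from the unit disc. We use the same letter for such a coordinate and for its pull-back to $M$.

\begin{lem}\label{normal}
Let $f_1,f_2$ be different Kodaira fibrations of a surface $M$, of any signature. Near each zero of $df_1\wedge df_2$ there are holomorphic coordinates $(x,y)$ on $M$, uniformizing coordinates $z_j$ on $B_j$, and an integer $m\geq2$, such that
\[
z_1=x,\qquad z_2=x+y^m .
\]
In particular, the zero set $R$ is smooth and unramified over both bases, and $\varphi_1=\varphi_2$ at each point of $R$.
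\end{lem}

\begin{proof}
Neither map is constant on a fiber of the other. Otherwise the fibers of $f_1$ and $f_2$ would have intersection number zero, and the fibrations would coincide. So $df_1\wedge df_2$ is not identically zero. Along $R$ we have $df_2=\lambda\,df_1$, where $\lambda$ is a nowhere vanishing holomorphic section of $\mathrm{Hom}(f_1^*TB_1,f_2^*TB_2)|_R$. It follows that both maps are non-constant on every irreducible component of $R$.

Measure $\lambda$ with the hyperbolic metrics. On the normalization of a component of $R$, the function $u=\log|\lambda|^2$ is smooth and satisfies
\[
\frac{i}{2\pi}\,\partial\bar\partial u=\varphi_2-\varphi_1=(e^u-1)\,\varphi_1 .
\]
Multiply by $u$ and integrate. The left side gives a non-positive number, while $u(e^u-1)\geq0$. Hence $u=0$, that is, $|\lambda|=1$ on $R$.

Now fix $P\in R$. Choose uniformizing coordinates vanishing at $P$, and rotate $z_2$ so that $dz_2=dz_1$ at $P$. On each local branch of $R$ through $P$, the functions $z_1$ and $z_2$ induce the same metric from the disc. So $z_2=\gamma(z_1)$ on that branch, for some automorphism $\gamma$ of the disc. We have $\gamma(0)=0$, and $\gamma'(0)=1$ by continuity of $\lambda$, so $\gamma$ is the identity. Thus $h=z_2-z_1$ vanishes on $R$ near $P$.

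Complete $x=z_1$ to coordinates $(x,y)$ centered at $P$, so that $R=\{h_y=0\}$. The function $h(0,y)$ vanishes at $y=0$ to some finite order $m\geq2$. For small $x$, the functions $h(x,\cdot)$ and $h_y(x,\cdot)$ have respectively $m$ and $m-1$ zeros near $0$, counted with multiplicity. Every zero of the second is a zero of the first. So if $h(x,\cdot)$ has $\ell$ distinct zeros, then $m-1=m-\ell$, and $\ell=1$. This zero $y_0(x)$ is holomorphic in $x$, being the mean of the $m$ roots. Therefore $h$ is $(y-y_0(x))^m$ times a unit, and we take an $m$th root of $h$ as the new coordinate $y$.
\end{proof}

From now on, cohomology classes are real unless coefficients are indicated. We identify curves with their Poincar\'e duals, and a dot denotes the intersection form, both for the complex orientation. Let $m_k$ be the value of $m$ along $R_k$, and put
\[
K=-c_1(M),\qquad L_j=[\varphi_j],\qquad X_k=(m_k-1)R_k,\qquad e_k=-\chi(R_k)>0 .
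\]
Then $L_j^2=0$ and $L_1\cdot L_2>0$. The divisor of $df_1\wedge df_2$ is $\sum X_k$, so Lemma \ref{normal} and the adjunction formula give
\begin{equation}\label{num}
K=L_1+L_2+\sum_k X_k,\qquad L_j\cdot R_k=e_k,\qquad R_k^2=-\frac{e_k}{m_k}.
\end{equation}
If $R$ is empty, then $K^2=2K\cdot L_1=2\chi(M)$, and so $\tau(M)=0$. Thus $n\geq1$ for a doubly fibered surface.

The proof of Theorem \ref{two} uses the classical fact that a line bundle with a holomorphic connection on a compact curve has degree zero.

\begin{proof}[Proof of Theorem \ref{two}]
Suppose that $f_1,f_2,f_3$ are pairwise different, and let $D_{ij}$ be the divisor of $df_i\wedge df_j$. Its class is $K-L_i-L_j$. We claim that every component $C$ of $D_{12}$ is a component of $D_{13}$. Assume that $C$ is not. Let $m-1$ be its multiplicity in $D_{12}$, and put $e=-\chi(C)$. By \eqref{num},
\begin{equation}\label{deg}
0\leq D_{13}\cdot C=(D_{12}+L_2-L_3)\cdot C=\frac{e}{m}-L_3\cdot C .
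\end{equation}

First we show that $C$ is disjoint from $D_{13}$. The hyperbolic metric of $C$ is the pull-back of that of $B_1$. At a point of $C\cap D_{13}$, Lemma \ref{normal} gives $\varphi_3=\varphi_1$, so the derivative of $f_3|_C$ has hyperbolic norm $1$ there. By the Schwarz--Pick lemma, $f_3|_C$ would then be a local isometry. This would give $L_3\cdot C=e$, contrary to \eqref{deg}. Hence $C\cap D_{13}=\emptyset$, and \eqref{deg} becomes
\begin{equation}\label{pos}
L_3\cdot C=e/m>0 .
\end{equation}

Near a point of $C$, choose uniformizing coordinates $z_1,z_2$ which agree on $C$, and any coordinate $w$ on $B_3$. Since $C$ misses $D_{13}$, the functions $x=z_1$ and $w$ are coordinates on $M$. In them, $C$ is a graph $w=g(x)$. The function $h=z_2-z_1$ has an expansion
\[
h=a(x)\,(w-g(x))^m\bigl(1+b(x)(w-g(x))+\cdots\bigr),\qquad a(x)\neq0 .
\]
Any other choice of $(z_1,z_2)$ is obtained by applying one automorphism $\gamma$ of the disc to both coordinates. This replaces $h$ by
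\[
\gamma(x+h)-\gamma(x)=\gamma'(x)\,h\,(1+O(h)).
\]
Because $m\geq2$, the function $b$ on $C$ is unchanged. On the other hand, if $w$ is replaced by $\tilde w=\zeta(w)$, then comparing expansions gives
\[
b=\tilde b\,\zeta'(g)+\frac m2\,\frac{\zeta''(g)}{\zeta'(g)} .
\]
The local holomorphic $1$--forms $\theta=\frac2m\,b\,dg$ on $C$ therefore satisfy
\[
\theta-\tilde\theta=d\log\zeta'(g).
\]
The functions $\zeta'(g)$ are transition functions for $f_3^*K_{B_3}|_C$, so these forms define a holomorphic connection on that bundle. Hence $L_3\cdot C=0$. This contradicts \eqref{pos} and proves the claim.

By symmetry, $D_{12}$ and $D_{13}$ have the same components. They also have the same multiplicities, since the equation $C^2=-e/m$ determines $m$. Thus $L_2=L_3$, which is impossible because $L_2\cdot L_3>0=L_2^2$.
\end{proof}

We return to a doubly fibered surface, and write $\ip{a}{b}=-a\cdot b$ for the intersection form of $\Mb$. Put $A=L_2-L_1$. By \eqref{num}, the classes $A,X_1,\dots,X_n$ are mutually orthogonal and have positive square on $\Mb$. In particular $b^+(\Mb)\geq n+1>1$. For each $s\in\{\pm1\}^n$, define
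\[
K_s=A+\sum_k s_kX_k .
\]

The form $\varphi_2-\varphi_1$ is symplectic on $\Mb$ away from $R$, and vanishes along $R$. We will perturb it so that each $R_k$ becomes symplectic, with whichever orientation we please. This combines Gompf's perturbation of Lagrangian surfaces \cite{g1} with the usual construction of symplectic forms on branched covers \cite{g2}. Choices of orientation for tori play a similar role in \cite{smith,vid}. The form $\beta$ below may be taken to be zero until the proof of Theorem \ref{classes}(c).

\begin{lem}\label{forms}
Let $v\in H^2(M)$ satisfy $\ip{v}{X_k}\neq0$ for all $k$, and let $s_k$ be the sign of $\ip{v}{X_k}$. There are closed $2$--forms $\xi,\sigma$, with $[\xi]=v$, having the following property. Let $\beta$ be a closed $2$--form which vanishes at each point of $R$ and satisfies
\[
\beta\wedge\varphi_1=\beta\wedge\varphi_2=0,\qquad \beta^2\leq0 .
\]
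If $\delta>0$ is small, and $\varepsilon>0$ is small depending on $\delta$, then
\[
\omega=\varphi_2-\varphi_1+\beta+\delta\xi+\varepsilon\sigma
\]
is a symplectic form on $\Mb$ with $c_1(\Mb,\omega)=-K_s$. If all $s_k=1$, it is deformation equivalent to $\omega_1$. If all $s_k=-1$, it is deformation equivalent to $-\omega_2$.
\end{lem}

\begin{proof}
Choose open tubular neighborhoods $U_k$ of the $R_k$, with disjoint closures. A class in $H^2(U_k)$ is determined by its value on $R_k$. We may therefore represent $v$ by a form $\xi$ which equals $-s_kc_k\varphi_1$ on $U_k$, where $c_k=|v\cdot R_k|/e_k>0$. Since the $R_k$ are disjoint and have non-zero squares, there is likewise a closed form $\sigma$ which equals $s_k\psi$ on $U_k$ for every $k$.

Put $\Omega=\varphi_2-\varphi_1+\beta+\delta\xi$. On $U_k$,
\[
\Omega^2=-2(1+s_k\delta c_k)\,\varphi_1\wedge\varphi_2+\beta^2 ,
\]
and the complement of the $U_k$ is compact. So for small $\delta$ we have $\Omega^2<0$ on $M\setminus R$. At points of $R_k$ we have $\Omega=-s_k\delta c_k\varphi_1$, and hence
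\[
\Omega\wedge\sigma=-\delta c_k\,\varphi_1\wedge\psi<0 .
\]
It follows that $\omega^2=\Omega^2+\varepsilon(2\,\Omega\wedge\sigma+\varepsilon\sigma^2)$ is negative on a fixed neighborhood of $R$ for all small $\varepsilon$. By compactness, it is then negative everywhere for small $\varepsilon$.

Let $U^{\pm}$ be the union of the $U_k$ with $s_k=\pm1$. The form $\beta$ restricts to zero on the fibers of both fibrations. So, for small $\delta$ and $\varepsilon$, the form $\omega$ is positive on $\ker df_1$ outside $U^-$, and negative on $\ker df_2$ outside $U^+$. The last two assertions of the lemma now follow from the uniqueness observed before the Example.

It remains to compute $c_1$. The square of the $(2,0)+(0,2)$ part of $\omega$ is non-negative. So $\omega$ is homotopic, through non-degenerate forms, to its $(1,1)$ part, which is a Hermitian form of signature $(1,1)$. The complex lines on which $\omega$ is negative form a disc in each $\mathbb P(T_PM)$. Hence $\ker df_2$, restricted to $M\setminus U^+$, extends to a complex line bundle $N\subset TM$ on which $\omega$ is negative. Reverse the complex structure on $N$ and keep it on the orthogonal complement of $N$. The result is compatible with the $(1,1)$ part of $\omega$, so
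\[
c_1(\Mb,\omega)=-K-2c_1(N).
\]
The map $df_1\colon N\to f_1^*TB_1$ is an isomorphism over $U^+$, since $\omega$ is positive on $\ker df_1$ there. Elsewhere it is the restriction of $df_1$ to $\ker df_2$, which vanishes exactly as $df_1\wedge df_2$ does. Therefore $c_1(N)=-L_1-\sum_{s_k=-1}X_k$, and \eqref{num} gives $c_1(\Mb,\omega)=-K_s$.
\end{proof}

For each $s$, fix a form $\omega_s$ given by the lemma with $v=\sum s_kX_k$ and $\beta=0$. To tell these forms apart we follow \cite{mct} in looking at the convex hull of the Seiberg--Witten basic classes. The basic classes of $\Mb$ form a set which is invariant under negation and under orientation-preserving diffeomorphisms. We need three further facts about them, all valid because $b^+(\Mb)>1$.

\begin{enumerate}
\item[(S1)] If $\omega$ is symplectic on $\Mb$, then $K_\omega=-c_1(\Mb,\omega)$ is basic \cite{t1}. If $\kappa$ is basic and $J$ is any $\omega$--compatible almost-complex structure, then $(K_\omega-\kappa)/2$ is dual to a $J$--holomorphic curve, possibly empty, reducible or non-reduced \cite{t2}. In particular $\ip{K_\omega-\kappa}{[\omega]}\geq0$.
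\item[(S2)] Every basic class satisfies $\ip{\kappa}{\kappa}\geq(2\chi+3\tau)(\Mb)$, since its moduli space has non-negative dimension \cite{mor}. The right side equals $\ip{K_s}{K_s}$, because $-K_s$ is the Chern class of an almost-complex structure.
\item[(S3)] If $\kappa$ is basic and $S$ is an embedded connected surface of positive genus with $\ip{S}{S}\geq0$, then $|\ip{\kappa}{S}|+\ip{S}{S}\leq-\chi(S)$; see \cite{km,mst}.
\end{enumerate}

We will deduce Theorem \ref{main} from parts (a) and (b) of the following result.

\begin{thm}\label{classes}
Let $(M,f_1,f_2)$ be a doubly fibered surface.
\begin{enumerate}
\item[(a)] Every basic class $\kappa$ of $\Mb$ satisfies $\ip{\kappa}{A}\leq\ip{A}{A}$. Equality holds exactly for the $2^n$ classes $K_s$.
\item[(b)] For every diffeomorphism $\Phi$ of $M$ there are a sign $\rho$, a permutation $\mu$ of $\{1,2\}$, a permutation $\nu$ of $\{1,\dots,n\}$, and diffeomorphisms $h_j\colon B_{\mu(j)}\to B_j$, such that
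\[
f_j\circ\Phi\simeq h_j\circ f_{\mu(j)},\qquad \Phi^*L_j=\rho L_{\mu(j)},\qquad \Phi^*X_k=\rho X_{\nu(k)} .
\]
\item[(c)] Suppose that there are non-zero holomorphic $1$--forms $\alpha_j$ on $B_j$ whose pull-backs to $R$ agree. Then the $2^{n+1}$ classes $\pm K_s$ are all the basic classes of $\Mb$. Consequently they are precisely the real first Chern classes of symplectic forms on $\Mb$.
\end{enumerate}
\end{thm}

The hypothesis of (c) holds in the Example, where both forms can be pulled back from $C$. It is inherited by finite unramified covers. The proof of (c) is modeled on the way Lee and Parker \cite{lp} confine curves to the zero set of a holomorphic $2$--form.

\begin{proof}
(a) The $K_s$ are basic by (S1), and they satisfy the equality. Let $\kappa$ be any basic class. Apply (S1) to the forms of Lemma \ref{forms} with $\beta=0$, and let $\varepsilon\to0$. For $v$ as in that lemma and all small $\delta>0$, we obtain
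\[
\ip{\kappa}{A+\delta v}\leq\ip{A}{A+\delta v}+\delta\sum_k|\ip{X_k}{v}| .
\]
Letting $\delta\to0$ gives the stated inequality. If equality holds, then
\[
\ip{\kappa-A}{v}\leq\sum_k|\ip{X_k}{v}|
\]
for a dense set of $v$, and hence for all $v$. Taking $v$ orthogonal to the $X_k$, and then $v=\pm X_k$, we find that $\kappa=A+\sum t_kX_k$ with $|t_k|\leq1$. By (S2), every $|t_k|$ equals $1$.

(b) Since $\tau(M)\neq0$, the map $\Phi$ preserves orientation. We use the following theorem \cite{kot}: if a compact complex surface is a smooth bundle whose base and fiber are closed oriented surfaces of genus at least $2$, then it has a Kodaira fibration whose kernel on $\pi_1$ is that of the bundle projection. Apply this to $f_j\circ\Phi$. By Theorem \ref{two}, the resulting fibration is $f_1$ or $f_2$; call it $f_{\mu(j)}$. The bases are aspherical, and every isomorphism of their fundamental groups is induced by a diffeomorphism. So $f_j\circ\Phi\simeq h_j\circ f_{\mu(j)}$ for some diffeomorphism $h_j$, and $\Phi^*L_j=\pm L_{\mu(j)}$. Since $\Phi^*L_1\cdot\Phi^*L_2>0$, the map $\mu$ is a permutation and the two signs have a common value $\rho$.

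The isometry $\rho\sgn(\mu)\Phi^*$ now fixes $A$ and preserves the set of basic classes. By (a), it permutes the $K_s$. These are the vertices of a box with edge vectors $\pm2X_k$, so $\Phi^*X_k=\pm X_{\nu(k)}$ for some permutation $\nu$. The sign is $\rho$, because $X_k\cdot L_j>0$ for all $j$ and $k$.

(c) Regard the $\alpha_j$ as forms on $M$, and put $\beta=\mathrm{Re}(\bar\alpha_1\wedge\alpha_2)$. At a point of $R$, the $\alpha_j$ agree on $TR$ and vanish on the common tangent line of the fibers. So they are equal there, and $\beta=0$ at that point. Moreover $\beta\wedge\varphi_j=0$, and
\[
\beta^2=-\tfrac12\,(i\alpha_1\wedge\bar\alpha_1)\wedge(i\alpha_2\wedge\bar\alpha_2)\leq0 .
\]
Thus $\beta$ is non-degenerate outside the curve $Z$ consisting of $R$ and the fibers over the zeros of the $\alpha_j$.

Fix $s$ and a basic class $\kappa$, and put $E=(K_s-\kappa)/2$. For each $t\in\RR$, Lemma \ref{forms} provides a symplectic form
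\[
\Omega_t=\varphi_2-\varphi_1+t\beta+\delta_t\xi+\varepsilon_t\sigma,\qquad 0<\delta_t,\varepsilon_t<1,
\]
with canonical class $K_s$. By (S1), $\ip{E}{[\Omega_t]}\geq0$ for all $t$, so $\ip{E}{[\beta]}=0$. Hence $\ip{E}{[\Omega_t]}$ is bounded.

Let $J_t$ be the $\Omega_t$--compatible almost-complex structure obtained by polar decomposition from a fixed Riemannian metric. By (S1), $E$ is represented by a $J_t$--holomorphic curve $C_t$. As $t\to+\infty$, the forms $\Omega_t/t$ converge smoothly to $\beta$. So the $J_t$, and the associated metrics of $\Omega_t/t$, converge smoothly on compact subsets of $M\setminus Z$.

Let $W$ be an open neighborhood of $Z$ which deformation retracts onto $Z$. By the monotonicity lemma \cite{sik}, there is $c>0$ such that, for large $t$, every closed $J_t$--holomorphic curve meeting $M\setminus W$ has $\Omega_t$--area at least $ct$. The area of $C_t$ is bounded, so $C_t\subset W$ for large $t$. Therefore $E$ is a linear combination of components of $Z$, and $\kappa$ lies in the span of $L_1,L_2,X_1,\dots,X_n$.

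Write $\kappa=aA+\sum t_kX_k+w$, with $w$ orthogonal to $A$ and to the $X_k$. Then $w$ is a multiple of the orthogonal projection of $L_1+L_2$ away from these classes. Since $L_1+L_2$ has negative square on $\Mb$, so does this projection. Hence $\ip{w}{w}<0$ unless $w=0$. Part (a), applied to $\pm\kappa$, gives $|a|\leq1$. Applying (S3) to $R_k$ gives
\[
|t_k|\,(m_k-1)\frac{e_k}{m_k}+\frac{e_k}{m_k}\leq e_k,
\]
that is, $|t_k|\leq1$. Now (S2) forces $|a|=|t_k|=1$ and $w=0$, so $\kappa$ is one of the listed classes. The last assertion follows from (S1) and the existence of the forms $\pm\omega_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{classes}(b), a diffeomorphism $\Phi$ satisfies $\Phi^*K_s=\rho\sgn(\mu)K_{s'}$, where
\begin{equation}\label{act}
s'_{\nu(k)}=\sgn(\mu)\,s_k .
\end{equation}
This defines an action of the diffeomorphism group on $\{\pm1\}^n$. Chern classes are invariant under deformation, so sign vectors in different orbits give inequivalent forms $\omega_s$.

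(i) If $\Phi$ takes the fibers of $f_1$ to those of $f_2$, then one of $\pm\Phi^*\omega_2$ is positive on the fibers of $f_1$. That form is deformation equivalent to $\omega_1$.

Conversely, suppose that $\omega_1$ and $\omega_2$ are equivalent. By Lemma \ref{forms}, the two constant sign vectors lie in one orbit. By \eqref{act}, some diffeomorphism has $\mu\neq\mathrm{id}$. It induces an isomorphism between the extensions of fundamental groups defined by $f_1$ and $f_2$. A surface bundle over a surface, with base and fiber of genus at least $2$, is determined by this extension \cite{ee}. So some diffeomorphism takes the fibers of $f_1$ to those of $f_2$.

(ii) Let $\ell$ be the number of minus signs in $s$. By \eqref{act}, the unordered pair $\{\ell,n-\ell\}$ is constant on orbits. If there is no diffeomorphism as in (i), then we have just seen that $\mu$ is always the identity, and $\ell$ itself is constant on orbits.

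(iii) A finite unramified cover of $M$ is again doubly fibered, by Stein factorization, and its tangency curve is the preimage of $R$. Let $M'$ be the pull-back of $f_1$ by the covering $R_1\to B_1$. Replacing $M$ by $M'$, we may assume that $R_1$ is a section of $f_1$. Then $F=(f_1,f_2)$ maps $R_1$ isomorphically onto the graph $\Gamma\subset Y=B_1\times B_2$ of a covering $h\colon B_1\to B_2$.

Choose a non-zero $b\in H^1(B_2,\ZZ)$, and put
\[
a=\mathrm{pr}_2^*b-\mathrm{pr}_1^*h^*b\in H^1(Y,\ZZ).
\]
This class vanishes on $\Gamma$, while $F^*a$ is non-zero on the fibers of both fibrations. Let $d$ be a prime which does not divide $\deg F$, and which is so large that these two restrictions remain non-zero modulo $d$.

The classes $a$ and $F^*a$ define $\ZZ_d$--covers $Y_d\to Y$ and $M_d\to M$, and $F$ lifts to $F_d\colon M_d\to Y_d$. The maps $M_d\to B_j$ have connected fibers, so they are the two fibrations of $M_d$. Let $T$ generate the deck group of $Y_d$. The graph $\Gamma$ lifts to disjoint curves $\Gamma_i=T^i\Gamma_0$, $i\in\ZZ_d$. They have negative self-intersection, so their homology classes are distinct. The curve $R_1$ lifts to components $S_i$ of the tangency curve of $M_d$, and $F_d$ maps $S_i$ isomorphically onto $\Gamma_i$. For $I\subset\ZZ_d$, let $s^I$ be the sign vector which is $-1$ on the $S_i$ with $i\in I$, and $+1$ on all other components.

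Consider a diffeomorphism $\Phi$ of $M_d$ with $\mu=\mathrm{id}$. By Theorem \ref{classes}(b), it covers the diffeomorphism $\Psi=h_1\times h_2$ of $Y$ up to homotopy. Since $d$ does not divide $\deg F$, the map $F^*$ is injective modulo $d$. So the kernel of $H^1(Y,\ZZ_d)\to H^1(M_d,\ZZ_d)$ is the line spanned by $a$, and $\Psi^*a=ua$ modulo $d$ for some unit $u$. Consequently $\Psi$ has a lift $\Psi_d$ to $Y_d$ with
\[
\Psi_d\circ T=T^u\circ\Psi_d,\qquad F_d\circ\Phi\simeq\Psi_d\circ F_d .
\]

Suppose that $\Phi$ takes $s^I$ to $s^{I'}$. Then $\Phi_*$ maps the classes $[S_i]$, $i\in I'$, bijectively onto the classes $\rho[S_j]$, $j\in I$. So $(\Psi_d)_*$ does the same for the $[\Gamma_i]$. If it takes $[\Gamma_{i_0}]$ to $\rho[\Gamma_{j_0}]$, then it takes every $[\Gamma_i]$ to $\rho[\Gamma_{j_0+u(i-i_0)}]$. Thus $I$ is the image of $I'$ under one of the $d(d-1)$ affine bijections of $\ZZ_d$.

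The diffeomorphisms with $\mu=\mathrm{id}$ form a subgroup of index at most $2$. Each orbit of the full diffeomorphism group therefore contains at most $2d(d-1)$ of the $2^d$ vectors $s^I$. Hence there are more than $2^{d-1}/d^2$ orbits.
\end{proof}

For Kodaira's examples, exponential growth is the true order of the number of structures that real Chern classes can distinguish. Indeed, $\chi(M_d)=d\,\chi(M')$, and the tangency curve of $M_d$ has at most $dn'$ components, where $n'$ is the number for $M'$. By Theorem \ref{classes}(c), at most $2^{dn'+1}$ such classes occur on $\Mb_d$. On the manifold $\Mb$ of the Example itself, exactly eight occur.

Two questions are not settled here. We do not know whether Theorem \ref{classes}(c) holds without its hypothesis on $1$--forms; in general, part (a) determines only one face of the convex hull of the basic classes. Nor do we know whether $\Mb$ can carry inequivalent symplectic forms with the same Chern class.

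\end{document}
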